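\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}{\sc Lemma}[section]
\newtheorem{proposition}{\sc Proposition}[section]
\newtheorem{remark}{\sc Remark}
\newtheorem{definition}{\sc Definition}[section]

\def\R{\mathbb R}
\def\A{\mathbb A}
\def\div{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\Cof{\operatorname{Cof}}
\def\sgn{\operatorname{sgn}}
\def\Do{D_{\rm out}}
\def\Di{D_{\rm in}}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cV{\mathcal V}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\eps{\epsilon}

\title[Global stability of the Riemann problem for ideal MHD]
{Global stability of the Riemann problem for the 3D incompressible ideal MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

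\begin{abstract}
We prove that the Riemann problem for the 3D incompressible ideal MHD equations is nonlinearly stable, globally in time, whenever the magnetic field crosses the initial interface. The jumps in the density, velocity and magnetic field may be arbitrarily large, and there is no viscosity, resistivity or surface tension. The solution consists of two Alfv\'en (rotational) discontinuities and a contact discontinuity, and each front converges to a limiting shape. In particular, Alfv\'en discontinuities of any strength are nonlinearly stable, and a transversal field suppresses the Kelvin--Helmholtz and Richtmyer--Meshkov instabilities for small localized perturbations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem and its background}
For nearly piecewise constant data, with a jump of any size across a surface transversal to the magnetic field, we construct global solutions of the incompressible ideal MHD equations:
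\begin{subequations}\label{mhd}
\begin{alignat}{2}
\partial_t\rho+\div(\rho u)&=0 &&\text{in }\R^3\times(0,\infty)\,,\label{mhd.a}\\
\partial_t(\rho u)+\div(\rho u\otimes u-B\otimes B)+\nabla p&=0 &&\text{in }\R^3\times(0,\infty)\,,\label{mhd.b}\\
\partial_tB-\curl(u\times B)&=0 &&\text{in }\R^3\times(0,\infty)\,,\label{mhd.c}\\
\div u=\div B&=0 &&\text{in }\R^3\times[0,\infty)\,,\label{mhd.d}\\
(\rho,u,B)&=(\rho_0,u_0,B_0)\quad &&\text{at }t=0\,.
\end{alignat}
\end{subequations}
Here $\rho$ is the density, $u$ the velocity, $B$ the magnetic field and $p$ the total pressure. Equations (\ref{mhd.a}) and (\ref{mhd.b}) balance mass and momentum, and (\ref{mhd.c}) is the induction law. All are understood in the sense of distributions. The initial fields are regular on each side
$$
\Omega_\pm=\{\pm(y_3-\psi(y_h))>0\}\,,\qquad y_h=(y_1,y_2)\,,
$$
of a graph $\Gamma$, and $\rho_0$ equals a constant $\rho_\pm=r_\pm^2$, $r_\pm>0$, in $\Omega_\pm$.

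The {\it Riemann problem} is the case in which $\psi=0$ and $(u_0,B_0)$ takes constant values $(u_\pm,B_\pm)$ in $\Omega_\pm$. By (\ref{mhd.d}), the normal components of the two states agree. We assume only that the normal magnetic field is not zero. After a Galilean transformation, a change of the unit of time, and possibly a change of the sign of $B$, this means that
\begin{equation}\label{normal}
u_\pm^3=0\,,\qquad B_\pm^3=1\,.
\end{equation}
The initial jump then splits into three planar fronts $y_3=\gamma_j(t)$, $j\in\{-,0,+\}$, where $\gamma_\pm(t)=\pm t/r_\pm$ and $\gamma_0=0$. Between the outer two, $(u,B)$ equals
\begin{equation}\label{middle}
u_*=\frac{r_+u_++r_-u_-+B_+-B_-}{r_++r_-}\,,\qquad
B_*=\frac{r_-B_++r_+B_-+r_+r_-(u_+-u_-)}{r_++r_-}\,.
\end{equation}
The middle front is a {\it contact discontinuity}: it moves with the fluid, and only $\rho$ jumps. The outer fronts are {\it Alfv\'en}, or {\it rotational}, {\it discontinuities} \cite{LL}: the quantities $\rho$, $p$, $B\cdot n$ and $u\pm B/\sqrt\rho$ are continuous, and the front moves with the velocity $u\pm B/\sqrt\rho$. Such a front is characteristic, like a vortex sheet, but the fluid passes through it, as it does through a shock. The question is whether this pattern survives three-dimensional perturbations.

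For compressible flow, the multidimensional theory of discontinuous solutions begins with Majda's shock fronts \cite{Ma}. Perturbed Riemann problems with several waves were solved locally in time by M\'etivier \cite{Me}, Chen \& Li \cite{ChLi}, and Luo \& Yu \cite{LuYu}. For MHD with $B\cdot n=0$, local existence of current-vortex sheets, under stability conditions, is due to Chen \& Wang \cite{ChWa} and Trakhinin \cite{Tr}, and to Sun, Wang \& Zhang \cite{SWZ} in the incompressible case. Global solutions with a strong tangential field in 2D were found by Cai \& Lei \cite{CaLe2} and, for the plasma-vacuum problem, by Cai \cite{Ca}.

When $B\cdot n\ne0$, compressible contact discontinuities were constructed locally in time by Morando, Trakhinin \& Trebeschi \cite{MTT} in 2D under a sign condition, and by Wang \& Xin \cite{WaXi2} in general. Wang \& Xin \cite{WaXi1} also obtained global interfaces in a transversal field, in the presence of resistivity and surface tension. Samtaney \cite{Sa} observed numerically that a normal field suppresses the Richtmyer--Meshkov instability. Wheatley, Pullin \& Samtaney \cite{WPS} explained this by solving (\ref{mhd}) linearized about a state of rest: two Alfv\'en fronts carry the vorticity away from the interface.

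For Alfv\'en discontinuities, the existing theory is linear. Syrovatskii found that they have no growing modes in an incompressible fluid (see \cite{LL,IlTr}), while Ilin \& Trakhinin \cite{IlTr} found that they can be violently unstable in a compressible one. Apart from the exact traveling waves in which $u\pm B/\sqrt\rho$ is constant, we know of no existence theorem for nonplanar Alfv\'en discontinuities, even for a short time. The global existence theorems of Bardos, Sulem \& Sulem \cite{BSS}, He, Xu \& Yu \cite{HXY}, Cai \& Lei \cite{CaLe1}, and Wei \& Zhang \cite{WeZh} concern small perturbations of a uniform state which are at least Lipschitz, and so exclude every jump.

\subsection{Main results}
For a function $G$ on a set $O$, let
$$
|G|_O=\sup_{y\in O}\Big(\langle y\rangle^3|G(y)|+\langle y\rangle^4\sum_{1\le|\alpha|\le5}|\partial^\alpha G(y)|\Big)\,,\qquad \langle y\rangle=(1+|y|^2)^{1/2}\,.
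$$

\begin{theorem}[Global stability of the Riemann problem]\label{thm1}
Let $\rho_\pm>0$, and let $u_\pm,B_\pm$ be any vectors satisfying (\ref{normal}). There are $\eps_1,C>0$, depending only on these states, with the following property. Suppose that $\psi\in C^5$, that $u_0,B_0\in C^5(\overline\Omega_\pm)$ are divergence-free in $\R^3$, and that
$$
\eps:=|\psi|_{\R^2}+\sum_\pm|(u_0-u_\pm,B_0-B_\pm)|_{\Omega_\pm}\le\eps_1\,.
$$
Then (\ref{mhd}) has a global solution such that:
\begin{enumerate}
\item[(i)] There are three graphs $\Gamma_j(t)=\{y_3=\gamma_j(t)+\psi_j(t,y_h)\}$, disjoint for $t>0$, with $\psi_j(0)=\psi$ and $\sup_t\|\psi_j(t)\|_{C^1}\le C\eps$. The solution satisfies the Alfv\'en jump conditions on $\Gamma_\pm(t)$ and the contact conditions on $\Gamma_0(t)$.
\item[(ii)] In each of the four remaining regions, $\rho$ is constant, $(u,B)$ is Lipschitz and within $C\eps$ of the corresponding planar state, and $|\nabla u|+|\nabla B|+|\nabla p|\le C\eps$. Moreover, $\int_0^\infty\|\nabla p\|_{L^\infty}dt\le C\eps$.
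\item[(iii)] Let $c_0$ and $c_\pm$ be the horizontal parts of $u_*$ and $u_\pm\pm B_\pm/r_\pm$. Then $\psi_j(t,\cdot+tc_j)$ converges in $C^1(\R^2)$ as $t\to\infty$.
\item[(iv)] If all higher derivatives of the data are $O(\langle y\rangle^{-4})$, of any size, then $\psi_j(t)$ is bounded in every $C^n(\R^2)$, uniformly in $t$.
\end{enumerate}
The solution is unique in the class described in Theorem \ref{thm2}.
\end{theorem}

\begin{remark}
Any of the three planar jumps may vanish. The theorem therefore contains the global stability of a single Alfv\'en discontinuity, and of a single contact discontinuity, of any strength. With $B_+=B_-$ and $u_+\ne u_-$, the data form a vortex sheet, which would be ill-posed without the field. With $u_\pm=0$ and $B_\pm=e_3$, part (iii) is a nonlinear version of the saturation of the Richtmyer--Meshkov instability found in \cite{WPS}.
\end{remark}

\subsection{Lagrangian representation of the MHD equations}
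We label the particles along the initial field lines, as in \cite{LXZ}. Let
\begin{equation}\label{labels}
\eta_0(x_h,0)=(x_h,\psi(x_h))\,,\qquad\partial_3\eta_0=B_0\circ\eta_0\,,\qquad v_0=u_0\circ\eta_0\,.
\end{equation}
The divergence conditions on the data become
\begin{equation}\label{constraints}
\det\nabla\eta_0=J_0(x_h)\,,\qquad\div\big(\Cof(\nabla\eta_0)^Tv_0\big)=0\quad\text{in }\R^3\,.
\end{equation}
Let $\eta$ be the flow of $u$ starting from $\eta_0$. The field is frozen into the flow, so $B\circ\eta=\partial_3\eta$. With $q=p\circ\eta$, $F=-(\nabla p)\circ\eta$, and $\rho=\rho_\pm$ for $\pm x_3>0$, system (\ref{mhd}) becomes
\begin{subequations}\label{lag}
\begin{align}
\rho\,\partial_t^2\eta-\partial_3^2\eta&=F\,,\label{lag.a}\\
(\nabla\eta)^TF+\nabla q&=0\,,\label{lag.b}\\
\det\nabla\eta&=J_0\,,\label{lag.c}\\
(\eta,\partial_t\eta)|_{t=0}&=(\eta_0,v_0)\,.\label{lag.d}
\end{align}
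\end{subequations}
The fronts are now the known planes $x_3=\gamma_j(t)$. The planar solution has $F=0$ and
$$
\bar\eta(t,x)=(x_h+\varphi(t,x_3),x_3)\,,
$$
where $\varphi$ is continuous, and linear in each of the four sectors cut out by the fronts.

Write $G(x)=\int\hat G(\xi,x_3)e^{i\xi\cdot x_h}d\xi$, and set
$$
\cV(G)(\xi)=|\xi|\int_\R|\hat G(\xi,x_3)|\,dx_3+\operatorname{Var}_{x_3\in\R}\hat G(\xi,x_3)\,,
$$
where the total variation includes the jumps. We represent the data by
$$
d=(\theta_0,\theta_1)=(\eta_0-\bar\eta(0),\,v_0-u_\pm)\,.
$$
We assume that $\theta_0$ is Lipschitz, and that for a.e.\ $\xi$ the transforms of $\partial_3\theta_0$ and $\theta_1$ are absolutely continuous on each half-line $\pm x_3>0$. Let
\begin{equation}\label{majorants}
m_d=|\widehat{\nabla_h\theta_0}(\cdot,0)|+\cV(\partial_3\theta_0)+\cV(\theta_1)\,,\qquad m_F=\int_0^\infty\cV(F(t))\,dt\,,
\end{equation}
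and put $\|d\|=\int m_d\,d\xi$ and $\|F\|=\int m_F\,d\xi$. We denote by $\cX$ the Banach space of vector fields $F$ with $\|F\|<\infty$ such that, for a.e.\ $(t,\xi)$, $\hat F(t,\xi,\cdot)$ is absolutely continuous away from the three points $\gamma_j(t)$.

\begin{theorem}[Small data in a scale-invariant norm]\label{thm2}
For any states satisfying (\ref{normal}), there are $\eps_0,C>0$ with the following property. If (\ref{constraints}) holds and $\|d\|\le\eps_0$, then (\ref{lag}) has a global Lipschitz solution with $F\in\cX$ and
$$
\|F\|+\|\nabla_{t,x}(\eta-\bar\eta)\|_{L^\infty}\le C\|d\|\,.
$$
Each $\eta(t)$ is a bi-Lipschitz map of $\R^3$ onto itself, and $d\mapsto F$ is Lipschitz continuous. Any Lipschitz solution on an interval $[0,T]$ with the same data, and with ${\bf 1}_{[0,T]}F\in\cX$, coincides with this one.
\end{theorem}

\begin{remark}
Both $\bar\eta$ and $\|d\|$ are invariant under $\eta\mapsto\lambda^{-1}\eta(\lambda t,\lambda x)$. In Theorem \ref{thm2}, the fields need not be Lipschitz even away from the fronts.
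\end{remark}

\begin{remark}
We do not claim uniqueness among all weak solutions of (\ref{mhd}), nor a threshold $\eps_0$ that is uniform as the field becomes tangent to $\Gamma$.
\end{remark}

\subsection{General methodology and outline}

\subsubsection{Horizontal layers}
Our setting resembles that of Coutand \& Shkoller \cite{CS}. In their study of the free-surface Euler equations, they work in Lagrangian variables and convolve only along the layers parallel to the boundary. This {\it horizontal convolution by layers} commutes with traces and respects the transport structure. The missing vertical derivative is then recovered from the divergence, the curl and the horizontal derivatives.

In (\ref{lag}) all three fronts are layers, and a convolution by layers leaves them sharp. In our norm, regularity is measured along the layers, and only total variation is measured across them. In this norm no derivative is lost, so the smoothed approximate problem of \cite{CS} can be replaced by a direct iteration.

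\subsubsection{Interaction of the two Alfv\'en families}
The source of the pressure is a product of two waves traveling in opposite directions, and each of its terms has only one vertical derivative. Its integral over space-time is bounded by the product of two $L^1$ norms. This is the mechanism of Glimm's interaction estimate \cite{Gl}; the separation of the two families is also the basis of \cite{BSS}. Along the layers we use the Wiener algebra, as Duchon \& Robert \cite{DuRo} did for analytic vortex sheets.

\subsubsection{The large jumps}
The jumps of the planar solution produce linear terms which are neither small nor of lower order. They reduce to three Volterra equations, one for each front. The action of each front on itself is an explicit convolution with a stable inverse. The remaining terms are either triangular, or decay like $e^{-c|\xi|t}$ as the fronts separate. Thus a frequency $\xi$ can be amplified only for a time of order $1/|\xi|$, and hence only by a bounded factor.

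\vspace{.1in}
\noindent{\bf Outline.} Sections \ref{sec_layers}--\ref{sec_transport} contain the function spaces and the elliptic and transport estimates. Sections \ref{sec_reduced}--\ref{sec_fixed} construct the solution of (\ref{lag}). Sections \ref{sec_lip} and \ref{sec_euler} prove Theorem \ref{thm1}, and Section \ref{sec_unique} proves uniqueness.

\subsection{Notation}
The constants $C,c>0$ depend only on the two states. Superscripts denote components, $\nabla_h=(\partial_1,\partial_2)$, and $k=|\xi|$. We identify $\xi$ with $(\xi,0)\in\R^3$. Square brackets denote a jump across a layer. On the side $\pm x_3>0$, we set
$$
r=r_\pm\,,\qquad\ell=r|x_3|\,,\qquad\Do=r(\partial_t+\partial_\ell)\,,\qquad\Di=r(\partial_t-\partial_\ell)\,.
$$
Then $\rho\partial_t^2-\partial_3^2=\Di\Do$, and the Alfv\'en front is $\ell=t$. The lines on which $t+\ell$ is constant are the {\it incoming} characteristics, and those on which $t-\ell$ is constant are the {\it outgoing} ones.

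We write $dF\wedge d\eta$ for the two-form in $x$ with components $\partial_{i_1}F\cdot\partial_{i_2}\eta-\partial_{i_2}F\cdot\partial_{i_1}\eta$, and
$$
\cD(F,G,H)=\sum\varepsilon^{i_1i_2i_3}\det(\partial_{i_1}F,\partial_{i_2}G,\partial_{i_3}H)\,,\qquad N=\partial_1\eta\times\partial_2\eta\,.
$$
The form $\cD$ is symmetric, $\cD(\eta,\eta,\eta)=6\det\nabla\eta$, and $\frac12\cD(F,\eta,\eta)=\Cof\nabla\eta:\nabla F$. A map is {\it causal} if its output on $[0,t]$ depends only on its input on $[0,t]$, for every $t$.

\section{Horizontal layers and the function spaces}\label{sec_layers}

Let $\A$ be the Wiener algebra on $\R^2$, with norm $|G|_\A=\int|\hat G|\,d\xi\ge\sup|G|$. The horizontal convolution by layers of \cite{CS} is
$$
K\star_hG(x_h,x_3)=\int_{\R^2}K(x_h-y_h)\,G(y_h,x_3)\,dy_h\,.
$$
It commutes with derivatives, with restriction to a layer, and with multiplication by functions of $(t,x_3)$, such as $\rho$ and $\nabla\bar\eta$. All of the linear operators below commute with it, and so act on each frequency $\xi$ separately. We therefore attach to each object a {\it majorant}, which is a function of $\xi$. For $d$ and $F$ these are given by (\ref{majorants}). Note that for $\xi\neq0$,
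\begin{equation}\label{sup}
\sup_{x_3}|\hat G(\xi,x_3)|\le\cV(G)(\xi)\,,
\end{equation}
since an integrable function of bounded variation tends to zero at infinity.

\begin{definition}
For $g=g(t,x_h)$, let $m_g=\int_0^\infty|\hat g|\,dt$. With $\delta_j=\delta(x_3-\gamma_j(t))$, let $\cN$ be the space of all $f=f_{\rm reg}(t,x)+\sum_jf_j(t,x_h)\delta_j$ such that
$$
m_f=\int_0^\infty\!\!\int_\R|\hat f_{\rm reg}|\,dx_3\,dt+\sum_jm_{f_j}\in L^1(\R^2)\,.
$$
We call the terms $f_j\delta_j$ atoms. A two-form $\omega$ is {\rm admissible} if it is closed in $x$, its components lie in $\cN$, and $\omega_{12}$ has no atoms.

The space $\cY$ consists of the triples $(f,\omega,g)$ in which $f\in\cN$ has no atom at $x_3=0$, $\omega$ is admissible, and $m_g\in L^1$. The majorant of a triple is the sum of those of its components.
\end{definition}

For $0\le\kappa\le1$ and $s\ge0$, an object with majorant $m$ is given the norm
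\begin{equation}\label{norms}
\|\cdot\|_{\kappa,s}=\int_{\R^2}(1+\kappa|\xi|)^sm(\xi)\,d\xi+\kappa\,\|m\|_{L^\infty}\,.
\end{equation}
For $\kappa=0$ the last term is omitted, and we recover $\|\cdot\|$. We call a multilinear map $T$ {\it layerwise bounded} if
$$
m_{T(G_1,\dots,G_n)}\le C\,m_{G_1}*\dots*m_{G_n}\,.
$$
The right-hand side of (\ref{norms}) is submultiplicative under convolution. Hence a layerwise bounded map is bounded in all of these norms, with a constant independent of $\kappa$ and $s$.

\section{A Hodge-type elliptic estimate}\label{sec_hodge}

\begin{lemma}\label{hodge}
For $f\in\cN$ and admissible $\omega$, there is a unique $F=\cE(f,\omega)\in\cX$ with
$$
\tfrac12\cD(F,\bar\eta,\bar\eta)=f\,,\qquad dF\wedge d\bar\eta=\omega\,.
$$
For a.e.\ $(t,\xi)$, $\cV(F(t))(\xi)$ is at most $C$ times the total mass of $(\hat f,\hat\omega)(t,\xi,\cdot)$. For $F=\cE(\sigma\delta_j,0)$,
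\begin{equation}\label{layer}
\hat F=\frac{\hat\sigma}2\Big(-\frac{i\xi}k,\ \sgn(x_3-\gamma_j)\Big)\,e^{-k|x_3-\gamma_j|}\,e^{i\xi\cdot(\varphi(t,x_3)-\varphi(t,\gamma_j))}\,.
\end{equation}
\end{lemma}

\begin{proof}
Fix $t$ and $\xi\ne0$, and write $F=F'\circ\bar\eta$. The map $\bar\eta(t)$ translates each layer, so $\hat F=e^{i\xi\cdot\varphi}\hat F'$. Since $|\partial_3\varphi|\le C$, the quantities $\cV(F)$ and $\cV(F')$ are comparable.

The equations become $\div F'=f'$ and $\curl F'=\omega'$. Here $f=f'\circ\bar\eta$, and $\omega'$ is the divergence-free field which represents the push-forward of $\omega$. Besides the phase, this push-forward only adds bounded multiples of $\omega_{12}$ to the other two components. The masses are therefore comparable as well.

Let $\nabla=(i\xi,\partial_3)$ and $K(x_3)=-e^{-k|x_3|}/(2k)$. Since $\partial_3^2-k^2$ is injective on $L^1(\R)$, the only integrable solution is
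$$
\hat F'=K*(\nabla\hat f'-\nabla\times\hat\omega')\,.
$$
The measures $k^2K$, $k\,\partial_3K$ and $\partial_3^2K=\delta+k^2K$ have mass at most $2$. This gives the estimate, and shows that $\hat F'$ is absolutely continuous away from the atoms. Formula (\ref{layer}) is a special case.
\end{proof}

\section{Transport estimates along the field lines}\label{sec_transport}

Given $d$ and $F\in\cX$, we solve
\begin{equation}\label{wave}
\rho\,\partial_t^2\theta-\partial_3^2\theta=F\,,\qquad(\theta,\partial_t\theta)|_{t=0}=d\,,
\end{equation}
by characteristics. On each side, set $W=\Do\theta$, $Z=\Di\theta$ and $G=F/r$. Then $\Di W=\Do Z=F$, so that
\begin{align}
W(t,\ell)&=W(0,t+\ell)+\int_0^tG(t',t+\ell-t')\,dt'\,,\label{W}\\
Z(t,\ell)&=Z(t_0,\ell-t+t_0)+\int_{t_0}^tG(t',\ell-t+t')\,dt'\,,\qquad t_0=\max(0,t-\ell)\,.\label{Z}
\end{align}
Equation (\ref{wave}) holds across $x_3=0$ exactly when $\partial_t\theta$ and $\partial_3\theta$ do not jump there. In terms of the traces $W_\pm,Z_\pm$ at $x_3=0\pm$, this reads
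\begin{equation}\label{reflect}
\partial_t\theta=\frac{W_++W_-}{r_++r_-}\,,\qquad\partial_3\theta=\frac{r_-W_+-r_+W_-}{r_++r_-}\,,\qquad Z_\pm=2r_\pm\partial_t\theta-W_\pm\,.
\end{equation}
These formulas determine the unique Lipschitz solution of (\ref{wave}). It depends linearly and causally on $(F,d)$.

\begin{lemma}\label{transport}
Let $m=m_d+m_F$. There is a function $E(\xi,\lambda)\ge0$ with $\int_\R E\,d\lambda\le Cm$ such that
\begin{gather}
|\widehat{\nabla W}|\le E(\xi,t+\ell)\,,\qquad|\widehat{\nabla Z}|\le E(\xi,t-\ell)\qquad\text{away from the fronts}\,,\label{env}\\
|\hat W|+|\hat Z|+|\widehat{\nabla_{t,x}\theta}|\le Cm\,,\label{bdd}\\
\int_0^\infty\Big(k|\hat W_\pm|+|\partial_t\hat W_\pm|+k|\hat W|_{x_3=\gamma_\pm(t)}\Big)\,dt\le Cm\,.\label{trace}
\end{gather}
As $\A$-valued functions of $(t,x_3)$, $\nabla_h\theta$ is continuous everywhere, $W$ is continuous on each closed side, and $Z$ is continuous on each closed sector. Moreover, $\nabla_hW$ is continuous along almost every incoming characteristic.
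\end{lemma}

\begin{proof}
We fix $\xi$ and omit the hats. By (\ref{sup}), $\int_0^\infty\sup_\ell|G|\,dt\le Cm$. Hence (\ref{W})--(\ref{reflect}) give $|W|+|Z|\le Cm$.

An incoming characteristic crosses the Alfv\'en front once, at time $(t+\ell)/2$. Differentiating (\ref{W}) therefore gives
\begin{equation}\label{dW}
\partial_\ell W=\partial_\ell W(0,t+\ell)+\int_0^t(\partial_\ell G)_{\rm reg}(t',t+\ell-t')\,dt'+\tfrac12[G]\Big(\frac{t+\ell}2\Big){\bf 1}_{\ell<t}\,,
\end{equation}
where the jump is taken in the direction of increasing $\ell$. In (\ref{dW}), and in $k$ times (\ref{W}), we take absolute values and extend the integrals over the whole characteristic. The result is a function of $t+\ell$, and by Fubini's theorem its integral is at most $Cm$.

This proves the bound on $\nabla W$. The bound on $k|W|$ holds at every point of almost every characteristic, including the points on the fronts. Since
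\begin{equation}\label{dtW}
\partial_tW_\pm=(\partial_\ell W+G)|_{\ell=0}\,,
\end{equation}
we also obtain (\ref{trace}).

An outgoing characteristic crosses no front. By (\ref{Z}), $\partial_\ell Z$ is the integral of $(\partial_\ell G)_{\rm reg}$ along it, plus
\begin{equation}\label{dZ}
\partial_\ell Z(0,\ell-t)\quad\text{if }\ell>t\,,\qquad(G-\partial_tZ)(t-\ell,0)\quad\text{if }\ell<t\,.
\end{equation}
By (\ref{reflect}) and (\ref{trace}), the functions $kZ_\pm$ and $\partial_tZ_\pm$ have $L^1$ norm at most $Cm$. The bound on $\nabla Z$ now follows in the same way.

Finally, $\partial_t\theta=(W+Z)/(2r)$, $\partial_3\theta=\pm(W-Z)/2$, and
$$
\nabla_h\theta(t,x_3)=\nabla_h\theta_0(0)+\int_0^{x_3}\nabla_h\partial_3\theta_0+\int_0^t\nabla_h\partial_t\theta\,.
$$
Together with (\ref{env}), this gives (\ref{bdd}). The continuity statements follow from these integrable bounds on the derivatives, from (\ref{W}) and (\ref{Z}), and from dominated convergence in $\xi$.
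\end{proof}

\section{The reduced problem and the interaction estimate}\label{sec_reduced}

We take $F\in\cX$ as the unknown. Let $\theta$ solve (\ref{wave}), and set
$$
\eta=\bar\eta+\theta\,,\qquad w=\Do\eta=\bar w+W\,,\qquad z=\Di\eta=\bar z+Z\,.
$$
By (\ref{middle}), $\bar w=r_\pm u_\pm\pm B_\pm$ is constant on each side. The function $\bar z$ is constant in each sector, and jumps by a horizontal vector $a_\pm$ across $x_3=\gamma_\pm(t)$. Define $\Phi(F,d)=(\Phi_1,\Phi_2,\Phi_3)$ by
\begin{subequations}\label{Phi}
\begin{alignat}{2}
\Phi_1&=\tfrac12\cD(F,\eta,\eta)+\cD(z,w,\eta)\qquad&&\text{in }\{x_3\ne0\}\,,\\
\Phi_2&=dF\wedge d\eta&&\text{in }\R^3\,,\\
\Phi_3&=\partial_t(N\cdot\partial_3\eta)&&\text{on }\{x_3=0\}\,.
\end{alignat}
\end{subequations}
No term of $\Phi_1$ or $\Phi_2$ contains more than one vertical derivative. Thus an atom is multiplied only by $\nabla_h\eta$ or $\nabla_hw$, and both have traces by Lemma \ref{transport}.

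Since $\Phi(0,0)=0$, we may write
$$
\Phi(F,d)=\cL F+\cL'd+Q(F,d)\,,
$$
where $\cL$ and $\cL'$ are linear, and $Q$ is the sum of a quadratic and a cubic map. Direct computation gives
\begin{equation}\label{L}
\cL F=\Big(\tfrac12\cD(F,\bar\eta,\bar\eta)\big|_{x_3\ne0}-\sum_\pm(a_\pm\cdot\nabla_hW^3)\,\delta_\pm\,,\ \ dF\wedge d\bar\eta\,,\ \ \cB F\Big)\,,
\end{equation}
where
\begin{equation}\label{B}
\cB F=\partial_t\big(\partial_3\theta^3+\partial_1\theta^1+\partial_2\theta^2-B_*^1\partial_1\theta^3-B_*^2\partial_2\theta^3\big)\big|_{x_3=0}\,.
\end{equation}
In these two formulas, $\theta$ and $W$ are computed with $d=0$.

\begin{lemma}[Interaction estimate]\label{interaction}
The linear, bilinear and trilinear maps that make up $\Phi$ take values in $\cY$. They are causal and layerwise bounded.
\end{lemma}

\begin{proof}
Each term of $\cD(F,\eta,\eta)$ and of $dF\wedge d\eta$ is a derivative of $F$, which lies in $\cN$, times factors which are either entries of $\nabla\bar\eta$ or bounded by (\ref{bdd}). Each term of $\Phi_3$ has one factor $\nabla_h\partial_t\theta$ or $\partial_t\partial_3\theta$. That factor is controlled by (\ref{reflect}) and (\ref{trace}), and the other factors are again bounded.

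In $\cD(z,w,\eta)$ we may replace $w$ by $W$. The regular part is a sum of products of $\nabla Z$, $\nabla W$ and $\nabla\eta$. If $E$ and $E'$ are the functions in (\ref{env}) for two inputs, then
$$
\iint E(\xi,t-\ell)\,E'(\xi',t+\ell)\,d\ell\,dt\le\frac12\int E(\xi,\lambda)\,d\lambda\int E'(\xi',\lambda)\,d\lambda\,.
$$
This gives the required convolution bound. The atoms lie on the Alfv\'en fronts, and are products of $[z]=a_\pm+[Z]$, $\nabla_hW$ and $\nabla_h\eta$. They are controlled by (\ref{bdd}) and (\ref{trace}).

It remains to check that $dF\wedge d\theta$ is admissible; the same argument applies to $dF\wedge d\bar\eta$. Its $(1,2)$ component has no atoms. If we mollify $\theta$ in $x$, then $\nabla_h\theta$ converges locally uniformly and $\partial_3\theta$ converges boundedly a.e. Hence $dF\wedge d\theta=d(F\cdot d\theta)$, which is closed.
\end{proof}

\begin{lemma}[Propagation of incompressibility]\label{equiv}
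Suppose that (\ref{constraints}) holds and that $F\in\cX$. Then $\Phi(F,d)=0$ on $(0,T)$ if and only if $\eta$ solves (\ref{lag}) on $(0,T)$ for some $q$.
\end{lemma}

\begin{proof}
Equations (\ref{lag.a}) and (\ref{lag.d}) hold by construction. Since $\Phi_2=d(F\cdot d\eta)$, the condition $\Phi_2=0$ is equivalent to (\ref{lag.b}). Let $J=\det\nabla\eta=N\cdot\partial_3\eta$.

\noindent{\bf Step 1. The equation for $J$.} We claim that on each side,
\begin{equation}\label{J}
\Do J=\div\big(\Cof(\nabla\eta)^Tw\big)\,,\qquad\Di\Do J=\Phi_1\,.
\end{equation}
The first identity holds for every Lipschitz map. If $\eta$ is smooth in $(t,x_3)$, the second is the product rule. In general, we mollify $\eta$ in the two variables $t\pm\ell$, on a small rectangle in $\{t>0,\ \ell>0\}$, and pass to the limit in each term.

The factors $\nabla_h\eta$ converge uniformly. The factor $\partial_3\eta$ converges boundedly a.e., and never multiplies an atom. This settles $J$ and $\cD(F,\eta,\eta)$. The regular parts of $\nabla z$ and $\nabla w$ converge a.e. By (\ref{env}), they are dominated by mollifications of integrable functions of $t-\ell$ and $t+\ell$, respectively, so their product converges in $L^1$.

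Finally, the atom of $\partial_3z$ lies on $t-\ell=0$ and has a continuous coefficient. It is multiplied by $\nabla_hw$. By Lemma \ref{transport}, $\nabla_hw$ is a continuous function of $t-\ell$ with values in $L^1(d(t+\ell);\A)$. So this term converges as well, and (\ref{J}) follows.

In particular, (\ref{lag.c}) implies that $\Phi_1=\Phi_3=0$.

\noindent{\bf Step 2. The converse.} Suppose that $\Phi_1=\Phi_3=0$. Then $\Do J$ is constant along incoming characteristics, all of which start at $t=0$. By the first identity in (\ref{J}), $\Do J$ is continuous up to $t=0$ as a distribution in $x$. By (\ref{constraints}), its initial value is
$$
r\div\big(\Cof(\nabla\eta_0)^Tv_0\big)\pm\partial_3J_0=0\,.
$$
Thus $\Do J=0$, and $J$ is constant along outgoing characteristics.

Those with $\ell>t$ start at $t=0$, where $J=J_0$. Those with $\ell<t$ start on $x_3=0$, where $J$ is independent of time because $\Phi_3=0$. By (\ref{middle}) and (\ref{reflect}), its limit there as $t\to0$ is
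$$
\frac{r_+r_-\,N\cdot[v_0]+r_-N\cdot\partial_3\eta_0(0+)+r_+N\cdot\partial_3\eta_0(0-)}{r_++r_-}=J_0\,,
$$
since (\ref{constraints}) includes the jump condition $N\cdot[v_0]=0$. This proves (\ref{lag.c}).
\end{proof}

\section{The linearized problem}\label{sec_linear}

\begin{proposition}\label{linear}
The operator $\cL:\cX\to\cY$ is a bijection. Its inverse is causal and layerwise bounded.
\end{proposition}

\begin{proof}
\noindent{\bf Step 1. Reduction to the fronts.}
Let $Y=(f,\omega,g)\in\cY$. By (\ref{L}) and Lemma \ref{hodge}, any solution of $\cL F=Y$ has the form
$$
F=\cE(f,\omega)+F_-+F_0+F_+\,,\qquad F_j=\cE(\sigma_j\delta_j,0)\,.
$$
We fix $\xi\ne0$ and omit the hats. From now on, $W$ is given by (\ref{W}) with zero data and with force $F_-+F_0+F_+$. The equation $\cL F=Y$ is then equivalent to
\begin{subequations}\label{volterra}
\begin{align}
\sigma_\pm-i(\xi\cdot a_\pm)\,W^3|_{x_3=\gamma_\pm(t)}&=g_\pm\,,\label{volterra.a}\\
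\cB(F_-+F_0+F_+)&=g_0\,.\label{volterra.b}
\end{align}
\end{subequations}
The functions $g_j$ collect $g$ and the contribution of $\cE(f,\omega)$. They depend causally on $Y$, and $m_{g_j}\le Cm_Y$ by Lemmas \ref{hodge} and \ref{transport}.

We must solve (\ref{volterra}) in $L^1(0,\infty)^3$, uniformly in $\xi$. A linear expression in $\sigma=(\sigma_-,\sigma_0,\sigma_+)$ will be called a {\it remainder} if its value at time $t$ is bounded by
\begin{equation}\label{remainder}
C\,k\,e^{-ckt}\,\|\sigma\|_{L^1(0,t)}\,.
\end{equation}

\noindent{\bf Step 2. The Alfv\'en fronts.}
The incoming characteristic that meets $x_3=\gamma_\pm$ at time $t$ lies at $\ell=2t-t'$ at time $t'<t$. It is ahead of this front, at distance $2(t-t')/r_\pm$, in the sector where $\partial_3\bar\eta=B_\pm$. Its distance from the other two fronts is at least $t/r_\pm$. By (\ref{layer}), those two fronts contribute only a remainder to (\ref{volterra.a}).

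The rest of the left-hand side of (\ref{volterra.a}) is
$$
T_\pm\sigma_\pm(t)=\sigma_\pm(t)-i\nu\int_0^te^{-\mu(t-t')}\sigma_\pm(t')\,dt'\,,
$$
where
$$
\nu=\pm\frac{\xi\cdot a_\pm}{2r_\pm}\,,\qquad\mu=\frac{2(k\mp i\xi\cdot B_\pm)}{r_\pm}\,.
$$
The Laplace symbol of $T_\pm$ is $(\tau+\mu-i\nu)/(\tau+\mu)$, and so
$$
T_\pm^{-1}\sigma(t)=\sigma(t)+i\nu\int_0^te^{-(\mu-i\nu)(t-t')}\sigma(t')\,dt'\,.
$$
Since $\nu$ is {\it real}, the jump shifts the frequency of this kernel without affecting its decay. The $L^1$ norm of the kernel is $|\nu|/\operatorname{Re}\mu\le|a_\pm|/4$.

\noindent{\bf Step 3. The contact front.}
Let $\beta=\xi\cdot B_*$ and $\lambda_\pm=k\mp i\beta$, and set
$$
F_0^*=\frac{\sigma_0}2\Big(-\frac{i\xi}k,\ \pm1\Big)e^{-\lambda_\pm|x_3|}\qquad\text{for }\pm x_3>0\,.
$$
Between the Alfv\'en fronts, $\partial_3\bar\eta=B_*$. Hence, by (\ref{layer}), $F_0-F_0^*$ vanishes for $\ell\le t$. It is continuous in $x_3$, and
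$$
k|F_0-F_0^*|+|\partial_3(F_0-F_0^*)|\le Cke^{-k|x_3|}|\sigma_0|\,.
$$
The incoming characteristics that reach $x_3=0$ at time $t$ meet the support of this difference only where $\ell\ge t/2$. By (\ref{W}), (\ref{reflect}), (\ref{dW}) and (\ref{dtW}), $\cB(F_0-F_0^*)$ is therefore a remainder.

The operator $T_0\sigma_0=\cB F_0^*$ is a convolution in time. By (\ref{W}), the traces $W_\pm$ generated by $F_0^*$ are obtained from $\sigma_0$ through the Laplace symbols
$$
\frac1{2(r_\pm\tau+\lambda_\pm)}\Big(-\frac{i\xi}k,\ \pm1\Big)\,,
$$
and they vanish at $t=0$. Substituting in (\ref{reflect}) and (\ref{B}), we find that the symbol of $T_0$ is
$$
\frac1{2(r_++r_-)}\left(\frac{r_-\tau+\lambda_+}{r_+\tau+\lambda_+}+\frac{r_+\tau+\lambda_-}{r_-\tau+\lambda_-}\right)
=\frac{P(\tau)}{2(r_++r_-)(r_+\tau+\lambda_+)(r_-\tau+\lambda_-)}\,,
$$
where
\begin{equation}\label{P}
P(\tau)=(r_+\tau+k)^2+(r_-\tau+k)^2+2\beta^2\,.
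\end{equation}
This quadratic has positive real coefficients, so its roots lie in $\operatorname{Re}\tau<0$. By homogeneity in $(\tau,\xi)$ and compactness of the unit circle, they satisfy $\operatorname{Re}\tau\le-ck$ and $|\tau|\le Ck$.

The reciprocal symbol is a constant plus a strictly proper rational function with these poles, and it is homogeneous of degree zero. Thus $T_0^{-1}$ is a constant plus a causal convolution with a kernel bounded by $Ck(1+kt)e^{-ckt}$.

\noindent{\bf Step 4. The coupled system.}
We have written (\ref{volterra}) as $T\sigma=(g_-,g_0,g_+)+R\sigma$, where $R\sigma$ is a remainder and
$$
T\sigma=\big(T_-\sigma_-\,,\ T_0\sigma_0+\cB(F_-+F_+)\,,\ T_+\sigma_+\big)\,.
$$
By Lemmas \ref{hodge} and \ref{transport}, the map $(\sigma_-,\sigma_+)\mapsto\cB(F_-+F_+)$ is causal and bounded on $L^1$, uniformly in $\xi$. Since $T$ is triangular, Steps 2 and 3 show that $T^{-1}$ has the same two properties. By (\ref{remainder}) and induction,
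$$
\|(T^{-1}R)^n\sigma\|_{L^1(0,t)}\le\frac1{n!}\Big(C\int_0^tke^{-ckt'}dt'\Big)^n\|\sigma\|_{L^1(0,t)}\le\frac{C^n}{n!}\|\sigma\|_{L^1(0,t)}\,.
$$
The Neumann series for $(I-T^{-1}R)^{-1}$ therefore converges. So (\ref{volterra}) has a unique solution, it depends causally on $Y$, and $m_{\sigma_j}\le Cm_Y$. Lemma \ref{hodge} then gives $m_F\le Cm_Y$.
\end{proof}

\begin{remark}
For $\beta=0$, the roots of (\ref{P}) are the damped modes in the linear solution of \cite{WPS}. The pole $\tau=-\mu+i\nu$ in Step 2 is consistent with Syrovatskii's stability result.
\end{remark}

\section{Existence of a fixed point}\label{sec_fixed}

By Proposition \ref{linear}, the equation $\Phi(F,d)=0$ is equivalent to
\begin{equation}\label{fixed}
F=\Psi(F,d):=-\cL^{-1}\big(\cL'd+Q(F,d)\big)\,.
\end{equation}
Let $\varrho\le1$, and suppose that $F,F',d,d'$ have norm at most $\varrho$. Lemma \ref{interaction} gives
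\begin{equation}\label{contraction}
\|\Psi(F,d)-\Psi(F',d')\|\le C_0\|d-d'\|+C_0\varrho\,\|F-F'\|\,,
\end{equation}
where we may assume that $C_0\ge1$. Also, $\Psi(0,0)=0$.

We fix $\varrho=1/(2C_0)$ and $\eps_0=\varrho/(4C_0)$. For $\|d\|\le\eps_0$, the map $\Psi(\cdot,d)$ is then a contraction of the ball $\|F\|\le\varrho$. Its fixed point satisfies $\|F\|\le2C_0\|d\|\le\varrho/2$, and is a Lipschitz function of $d$.

By Lemma \ref{equiv}, $\eta=\bar\eta+\theta$ solves (\ref{lag}), and by (\ref{bdd}), $|\nabla_{t,x}\theta|\le C\|d\|$. After decreasing $\eps_0$, the map $\eta\circ\bar\eta^{-1}$ differs from the identity by a map with Lipschitz constant at most $1/2$. So $\eta(t)$ is a bi-Lipschitz bijection of $\R^3$, uniformly in $t$. This proves Theorem \ref{thm2} apart from uniqueness.

The same constant $C_0$ serves for all of the norms (\ref{norms}). Running the same iteration in these norms, we find that
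\begin{equation}\label{higher}
\|F\|_{\kappa,s}\le2C_0\|d\|_{\kappa,s}\qquad\text{whenever }\|d\|_{\kappa,s}\le\eps_0\,.
\end{equation}

\section{A posteriori Lipschitz estimates}\label{sec_lip}

\begin{lemma}\label{lip}
Suppose in addition that
\begin{equation}\label{lipdata}
\|d\|_{1,1}+\sup_{x_3\ne0}\big(|\partial_3^2\theta_0|_\A+|\partial_3\theta_1|_\A\big)\le\eps\,,
\end{equation}
with $\eps$ small enough. Then $|\nabla w|_\A+|\nabla z|_\A+|F|_\A\le C\eps$ for a.e.\ $(t,x_3)$.
\end{lemma}

\begin{proof}
In this proof, $|\cdot|$ denotes the norm of $\A$. By (\ref{higher}), (\ref{bdd}) and (\ref{sup}),
\begin{equation}\label{hor}
|\nabla_hw|+|\nabla_hz|\le C\eps\,,\qquad\int_0^\infty\sup_{x_3}|\nabla_hF|\,dt\le C\eps\,.
\end{equation}
By (\ref{env}), the integral of $|\nabla w|$ along an outgoing characteristic is at most $C\eps$. So is the integral of the regular part of $|\nabla z|$ along an incoming one, and the integral of either in $x_3$ at a fixed time.

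\noindent{\bf Step 1. The vertical derivative of $F$.}
As in \cite[Section 6]{CS}, we solve the divergence and curl equations for the vertical derivative. The equations $\Phi_1=\Phi_2=0$ prescribe the scalar products of $\partial_3F$ with $\partial_1\eta$, $\partial_2\eta$ and $N$. The matrix formed by these three vectors is within $C\eps$ of the identity in $\A$. Hence
\begin{equation}\label{d3F}
|\partial_3F|\le C\big(|\nabla_hF|+|\nabla_hz|\,|\nabla w|+|\nabla_hw|\,|\nabla z|\big)
\end{equation}
away from the fronts, and $|[F]|\le C|\nabla_hw|\le C\eps$ on the Alfv\'en fronts.

\noindent{\bf Step 2. The incoming wave.}
Let $M$ be the supremum of $|\partial_3w|$ on one incoming characteristic. It is finite for almost every characteristic, by (\ref{env}). Formula (\ref{dW}), with (\ref{hor}) and Step 1, gives $M\le C\eps+C\eps M$. Thus $|\nabla w|\le C\eps$.

\noindent{\bf Step 3. The pressure gradient.}
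Let $H(t)=\int\cV(F(t))\,d\xi$, which is finite for a.e.\ $t$. On $x_3=0$, the equation $\Phi_3=0$ and (\ref{hor}) give $|N\cdot\partial_t\partial_3\eta|\le C\eps$. By (\ref{reflect}), (\ref{dtW}) and Step 2,
$$
(r_++r_-)\,\partial_t\partial_3\eta=r_+r_-[F/\rho]+O(\eps)\,.
$$
Since $|N-e_3|\le C\eps$, it follows that $|[F^3/\rho]|\le C\eps(1+H)$.

Now write $F=\cE(f,\omega)+\cE(\sigma_0\delta_0,0)$, where $f$ has no atom at $x_3=0$. By $\Phi_1=\Phi_2=0$ and (\ref{hor}), the mass of $(\hat f,\hat\omega)(t)$ in $(\xi,x_3)$ is at most $C\eps(1+H)$. By (\ref{layer}), the second term contributes $\frac12(\rho_+^{-1}+\rho_-^{-1})\sigma_0$ to $[F^3/\rho]$. Hence $|\sigma_0|\le C\eps(1+H)$. Lemma \ref{hodge} gives $H\le C\eps(1+H)$, and so $|F|\le H\le C\eps$.

\noindent{\bf Step 4. The outgoing wave.}
By Steps 2 and 3, together with (\ref{lipdata}), (\ref{reflect}) and (\ref{dtW}), the starting values (\ref{dZ}) are bounded by $C\eps$. The argument of Step 2, applied on outgoing characteristics, then gives $|\nabla z|\le C\eps$.
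\end{proof}

\section{Return to Eulerian variables}\label{sec_euler}

\begin{proof}[Proof of Theorem \ref{thm1}]
\noindent{\bf Step 1. The initial labels.}
In $\overline\Omega_\pm$ we have $B_0\cdot(-\nabla\psi,1)\ge1/2$. So the field line (\ref{labels}) stays in $\Omega_\pm$ for $\pm x_3>0$, and satisfies $|\eta_0^3|\ge|x_3|/2-\eps$. Along it, $B_0-B_\pm$ and its first five derivatives are $O(\eps\langle x_3\rangle^{-3})$. Differentiating (\ref{labels}) in $x_h$ and using Gronwall's inequality, we obtain
$$
|\nabla_h^n\theta_0|\le C\eps\,,\qquad0\le n\le5\,.
$$
Since also $|\partial_3\theta_0|\le\eps$, the map $\eta_0$ is a bi-Lipschitz bijection, and $\langle\eta_0(x)\rangle$ is comparable to $\langle x\rangle$.

Let $G$ be either $\partial_3\theta_0=(B_0-B_\pm)\circ\eta_0$ or $\theta_1=(u_0-u_\pm)\circ\eta_0$. By the chain rule, for $x_3\neq0$,
$$
|G|\le C\eps\langle x\rangle^{-3}\,,\qquad|\nabla_h^n\nabla G|\le C\eps\langle x\rangle^{-4}\,,\qquad0\le n\le4\,.
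$$
It follows that $m_d+\sup_{x_3\ne0}|\partial_3\hat G|\le C\eps\langle\xi\rangle^{-4}$. Hence (\ref{lipdata}) holds with $C\eps$ in place of $\eps$.

By Liouville's formula, $\det\nabla\eta_0$ is constant on each half of a field line. Its value is the trace of $B_0\cdot(-\nabla\psi,1)$ on $\Gamma$, which is the same from both sides. The second condition in (\ref{constraints}) is the Piola transform of $\div u_0=0$. Thus Section \ref{sec_fixed} and Lemma \ref{lip} apply if $\eps_1$ is small.

\noindent{\bf Step 2. The Eulerian solution.}
Define $(\rho,u,B,p)$ by composing $(\rho,\partial_t\eta,\partial_3\eta,q)$ with $\eta^{-1}$. Let $\phi$ be a test vector field, and let $\phi'=\phi\circ\eta$. Then
$$
\partial_t\phi'=(\partial_t\phi+u\cdot\nabla\phi)\circ\eta\,,\qquad\partial_3\phi'=(B\cdot\nabla\phi)\circ\eta\,,\qquad dy=J_0(x_h)\,dx\,.
$$
The weak forms of (\ref{mhd.b}) and (\ref{mhd.c}) are therefore
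\begin{align*}
\iint J_0\,(\rho\,\partial_t\eta\cdot\partial_t\phi'-\partial_3\eta\cdot\partial_3\phi'+F\cdot\phi')\,dx\,dt&=0\,,\\
\iint J_0\,(\partial_3\eta\cdot\partial_t\phi'-\partial_t\eta\cdot\partial_3\phi')\,dx\,dt&=0\,.
\end{align*}
The first is (\ref{lag.a}), and the second is the equality of mixed derivatives. For scalar $\phi$, the integrals of $J_0\rho\,\partial_t\phi'$, $J_0\,\partial_t\phi'$ and $J_0\,\partial_3\phi'$ vanish. This gives (\ref{mhd.a}) and (\ref{mhd.d}). The data are attained in $L^1_{\rm loc}$, by Lemma \ref{transport}.

Part (ii) follows from (\ref{bdd}), Lemma \ref{lip}, the identity $(\nabla p)\circ\eta=-F$, and (\ref{sup}).

\noindent{\bf Step 3. The fronts.}
Let $\Gamma_j(t)$ be the image under $\eta(t)$ of the layer $x_3=\gamma_j(t)$. It is parameterized by
$$
x_h\mapsto(x_h+tc_j,\gamma_j(t))+\Theta_j(t,x_h)\,,\qquad\Theta_j=\theta|_{x_3=\gamma_j(t)}\,,\qquad\Theta_j(0)=\psi\,e_3\,.
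$$
We have $\partial_t\Theta_\pm=W/r_\pm$, and $\partial_t\Theta_0$ is given by (\ref{reflect}). Since $1/|\xi|$ is locally integrable in $\R^2$, (\ref{trace}) gives
$$
\int_0^\infty\big(|\partial_t\Theta_j|_\A+|\nabla_h\partial_t\Theta_j|_\A\big)\,dt\le C\int\Big(1+\frac1{|\xi|}\Big)(m_d+m_F)\,d\xi\le C\eps\,.
$$
Thus $\Theta_j(t)$ is $O(\eps)$ in $C^1$, and it converges in $C^1$ to a limit with uniformly continuous gradient. Inverting the horizontal part of the parameterization gives the graphs in (i) and the convergence in (iii). The graphs are disjoint for $t>0$ because $\eta(t)$ is injective.

The pressure is Lipschitz in space, and $N\cdot\partial_3\eta=J_0$ on both sides of each front. Across $\Gamma_0$, both $u$ and $B$ are continuous by (\ref{reflect}). Across $\Gamma_\pm$, the vector $w/r=(u\pm B/r_\pm)\circ\eta$ is continuous, and it is the velocity of the parameterization. These are the stated jump conditions.

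\noindent{\bf Step 4. Smoothness of the fronts.}
Under the hypothesis of (iv), the argument of Step 1 shows that $m_d$ decays faster than any power of $|\xi|$. We may assume that $\|d\|<\eps_0$. For each $s$, dominated convergence then provides $\kappa>0$ with $\|d\|_{\kappa,s}\le\eps_0$. By (\ref{higher}) and (\ref{bdd}), all horizontal derivatives of $\theta$ are bounded uniformly in time. This proves (iv).
\end{proof}

\section{Uniqueness}\label{sec_unique}

Let $\eta'$ be a Lipschitz solution of (\ref{lag}) on $[0,T]$ with the same data, and suppose that its force $F'$, extended by zero, lies in $\cX$. Then $\eta'-\bar\eta$ is the solution of (\ref{wave}) with force $F'$. By Lemma \ref{equiv}, $\Phi(F',d)=0$ on $(0,T)$. Since $\cL^{-1}$ is causal, $F'=\Psi(F',d)$ on $(0,T)$.

Let $t_*$ be the largest time in $[0,T]$ such that $F'=F$ on $(0,t_*)$, and suppose that $t_*<T$. The function $t\mapsto\|{\bf 1}_{[0,t]}F'\|$ is continuous, and is at most $\varrho/2$ at $t_*$. So it is at most $\varrho$ at some $t\in(t_*,T]$. By causality and (\ref{contraction}),
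$$
\|{\bf 1}_{[0,t]}(F-F')\|\le\tfrac12\|{\bf 1}_{[0,t]}(F-F')\|\,.
$$
Hence $F'=F$ on $(0,t)$, which contradicts the choice of $t_*$. Therefore $\eta'=\eta$ on $[0,T]$, and the proofs of Theorems \ref{thm1} and \ref{thm2} are complete.

\end{document}
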